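# Causal identification from multiple datasets is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a causal graph and a list of available distributions, is a target distribution uniquely determined? A complete solution of this data-fusion problem has remained open, and do-calculus was recently shown to be incomplete for it. We prove that the problem is undecidable and that no sound, effective calculus is complete for it. This holds even when there are no latent confounders, the inputs and target are observational marginals, the graph has only one undirected cycle, and the number of datasets is bounded by an absolute constant. As a corollary, conditional independence implication is undecidable for strictly positive distributions.

## 1. Introduction

### The problem

Let $G$ be a finite directed acyclic graph. A *model* of $G$ assigns to each vertex a standard Borel state space and a Markov kernel from the states of its parents. These kernels define a joint law in the usual way. A model is *finite positive* if all state spaces are finite and the joint law has full support.

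An *instance* $(G,\mathcal D,Q)$ consists of $G$, a family $\mathcal D$ of vertex sets called *datasets*, and a vertex set $Q$ called the *target*. A *counterexample* is a pair of models, on the same state spaces, whose marginals agree on every $D\in\mathcal D$ but differ on $Q$. The instance is *identifiable* if it has no finite positive counterexample. As is standard in nonparametric identification, the sizes of the state spaces are not prescribed.

This is a special case of the following problems.

- Identification under partial observability [LB20], or *universal identifiability* (uID) [KNK26], allows latent confounders, inputs $P(A_i\mid do(B_i))$, and a causal target.
- The *generalized identification problem* [THK21] also allows conditional inputs $P(A_i\mid do(B_i),C_i)$.

### Previous results

Complete algorithms are known for a single observational distribution [SP06, HV06]. They are also known for collections of experiments that each measure all remaining observed variables [LCB19, KMEK22]. For arbitrary datasets, Lee and Bareinboim [LB20] gave a sufficient criterion, and Tikka, Hyttinen and Karvanen [THK21] gave a sound search over do-calculus.

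The strongest negative result I know is due to Kivva, Novik and Kiyavash [KNK26]. They exhibit an identifiable instance that do-calculus cannot derive. Their example is solved by linear algebra, so it leaves room for a stronger complete algorithm. Karvanen [Kar26] lists a complete characterization as open in December 2026.

Conditional independence (CI) implication is undecidable for finite random variables, by Li [Li23] and Kühne and Yashfe [KY22]. Related results appear in [Li24, IIM24]. These problems allow constraints to be imposed on a distribution beyond those of one graph. An identification instance admits every model of its graph and only compares pairs of models. Moreover, the reductions in [Li23, KY22] encode functional dependencies among nonconstant variables, which positivity excludes.

### New results

A *program* below takes no input and either accepts, rejects, or runs forever.

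**Theorem 1.** There is a computable map from programs $\pi$ to instances $I(\pi)$ with the following properties.

1. If $\pi$ accepts, then $I(\pi)$ has no counterexample, even with arbitrary standard Borel state spaces and without positivity.
2. If $\pi$ rejects, then $I(\pi)$ has a finite positive counterexample with rational probabilities.

Every vertex of the graph is a root or a sink, the underlying undirected graph has exactly one cycle, and the target is the set of sinks. In addition, either one of the following can be arranged:

- **(a)** The cycle has length six, and all but three variables in the counterexample have at most four values.
- **(b)** The number of datasets and the maximum degree are bounded by an absolute constant.

**Corollary 2.** Identifiability is $\Pi^0_1$-complete. Hence uID and the generalized identification problem are undecidable. No sound proof system with recursively enumerable theorems establishes all identifiable instances. No computable function of the instance bounds the state-space sizes needed for a finite positive counterexample.

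**Corollary 3.** CI implication, for statements on disjoint sets of variables, is undecidable over strictly positive finite distributions. It is also undecidable over every larger class of distributions on standard Borel spaces, and over real random vectors with everywhere positive Lebesgue density.

### The method

The starting idea comes from the partial Markov categories of Di Lavore, Román and Sobociński [DRS25]. Observing the output of a channel turns it into an unnormalised process, which can still be composed with other processes. The probability of the observations is the scalar, or *validity*, of the resulting closed diagram. We use this idea concretely, so no category theory is required.

Observing the sinks of our graph turns its mechanisms into unnormalised kernels arranged around a cycle. The validity is the trace of their product. These kernels can also be composed in ways that describe neither of the two models being compared: we can mix mechanisms from both, and we can go around the cycle many times. A short mixing argument also underlies the example in [KNK26].

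Each dataset gives a local rewriting rule for such products. We choose the rules to simulate a Turing machine, whose tape is the unrolled cycle. Acceptance forces the two cycle operators to have equal large powers, and hence equal traces. Rejection gives a finite automaton from which we build a counterexample.

## 2. From machines to rewriting

A *system of period $p$* consists of a finite alphabet and, for each $i\in\mathbb Z/p$, a set $R_i$ of rules
$$a_1a_2\leftrightarrow b_1b_2 .$$
Positions in a word are numbered from $0$. A rule in $R_i$ may be applied, in either direction, at positions $r,r+1$ whenever $r\equiv i\pmod p$. Write $\approx$ for the resulting equivalence relation on words.

An *invariant based at the letter $\alpha$* is a regular language $L$ that is closed under $\approx$, contains the empty word, and satisfies
$$\alpha^p w\in L\iff w\in L .$$

The next lemma adapts Post's simulation of machines by reversible rules [Pos47]. Using rejecting computations to obtain finite models follows the pattern of Gurevich's work on finite semigroups [Gur66].

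**Lemma 4.** Let $\mathcal M$ be a deterministic Turing machine, $x\in\{0,1\}^m$, and $p\ge\max(3,m+2)$. One can compute a system of period $p$ on an alphabet $\Sigma$, a letter $\alpha$, and a set $\Delta\subseteq\Sigma\setminus\{\alpha\}$ of *dead* letters containing distinct letters $f,g$, such that:

1. All $R_i$ lie in a finite set $R$ of rules, each satisfying $a_1\ne b_1$ and $a_2\ne b_2$. Both $\Sigma$ and $R$ depend only on $\mathcal M$.
2. If $\mathcal M$ accepts $x$, then $\alpha^n\approx f^n\approx g^n$ for all sufficiently large $n$.
3. If $\mathcal M$ rejects $x$, there is an invariant based at $\alpha$ in which no dead letter occurs.

*Proof.* Put the machine in the following standard form. Its tape alphabet contains $0,1$, a blank $\square$, and end markers $\vdash,\dashv$. A *configuration* is obtained from a word $\vdash y\dashv$, where $y$ has no end markers, by replacing exactly one symbol $s$ with a head letter $(q,s)$. The initial configuration is $\vdash x\,\square\,(q_0,\dashv)$. Let $\alpha$ be a new letter, representing unused space.

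There are no instructions for the accepting and rejecting states. Every other pair $(q,s)$ has one instruction, of one of three types:
$$
\begin{array}{lll}
\text{right:}&(q,s)\,t\to s'\,(q',t)&\text{where }s\ne{\dashv},\text{ for all tape symbols }t\ne{\vdash};\\
\text{left:}&t\,(q,s)\to(q',t)\,s'&\text{where }s\ne{\vdash},\text{ for all tape symbols }t\ne{\dashv};\\
\text{grow:}&(q,\dashv)\,\alpha\to\square\,(q',\dashv).
\end{array}
$$
If $s$ is an end marker then $s'=s$, and otherwise $s'$ is not an end marker. Put all these rules in every $R_i$.

Add a new state $\ell$ that loads the input, with the rules
$$
\begin{array}{lll}
\text{start:}&\alpha\alpha\to{\vdash}\,(\ell,\dashv)&\text{in }R_0;\\
\text{load:}&(\ell,\dashv)\,\alpha\to x_i\,(\ell,\dashv)&\text{in }R_i,\quad 1\le i\le m;\\
&(\ell,\dashv)\,\alpha\to\square\,(q_0,\dashv)&\text{in }R_{m+1}.
\end{array}
$$
The arrows only name a forward direction. All rules may be used both ways.

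Finally, add letters $f,g,h$. Let $\Delta$ consist of these and all head letters with the accepting state. Put in every $R_i$ all *dead rules*: those rules $a_1a_2\leftrightarrow b_1b_2$ with a dead letter on each side and with $a_1\ne b_1$, $a_2\ne b_2$. Let $R$ consist of all the rules above, including the load rules for both input symbols. Property 1 holds by inspection.

*Acceptance.* For all large $n$, simulating the computation transforms $\alpha^n$ into a word containing a dead letter. Any two two-letter words $a_1a_2$ and $b_1b_2$ containing dead letters are connected by two dead rules: pass through $u_1u_2$, where $u_k\in\{f,g,h\}\setminus\{a_k,b_k\}$. We can therefore spread $f$, or $g$, over the whole word. This proves property 2.

*Rejection.* Place a configuration at a position divisible by $p$ and follow it by $\alpha$'s. The forward right, left, grow and load rules give it at most one successor. A successor is never shorter than its predecessor.

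Let $C$ be the set of all configurations from which the final configuration of the rejecting run is reached in zero or more steps. It is finite by the length bound. It is closed under predecessors by definition, and under successors by determinism. It contains ${\vdash}(\ell,\dashv)$ and no accepting configuration.

Let $L$ consist of all concatenations of blocks from $C\cup\{\alpha\}$ in which every block from $C$ starts at a position divisible by $p$. This language is regular, contains the empty word, and uses no dead letters. It also satisfies $\alpha^pw\in L\iff w\in L$.

It remains to check closure. Dead rules never apply. The start rule exchanges two $\alpha$-blocks with the block ${\vdash}(\ell,\dashv)$ at an allowed position. Each side of any other rule contains a head letter. By the end-marker restrictions, the other letter on that side lies in the same configuration block, unless it is the $\alpha$ consumed by a grow or load rule. Applying the rule therefore replaces one configuration by a successor or predecessor with the same starting position, possibly consuming or releasing one $\alpha$. The result lies in $L$. ∎

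## 3. From rewriting to switches

Datasets will supply only rules of a special form. Let $J$ be a finite set of *switches*, and take the subsets of $J$ as letters. Write $\mathbf 0$ for the letter $\varnothing$ and $\mathbf 1$ for the letter $J$. A *move* is a pair $(F,F')$ of subsets of $J$. It stands for all the rules
$$
c\,d\ \leftrightarrow\ (c\cup F)\,(d\cup F')
\qquad\text{with }c\cap F=d\cap F'=\varnothing. \tag{1}
$$
A *switch system* of period $p$ specifies a set of moves at each residue modulo $p$.

A move cannot inspect switches that it does not change. Also, complementing every letter preserves the family (1), and hence preserves $\approx$. Despite these restrictions, switch systems can simulate Lemma 4.

**Lemma 5.** From the system of Lemma 4 one can compute a switch system of the same period such that:

1. The set $J$ depends only on $\mathcal M$, and there are at most $2|R|+2$ distinct moves.
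2. If $\mathcal M$ accepts $x$, then $\mathbf 0^n\approx\mathbf 1^n$ for all sufficiently large $n$.
3. If $\mathcal M$ rejects $x$, there is an invariant $L'$ based at $\mathbf 0$ in which $\mathbf 1$ does not occur.

*Proof.* Introduce a set of new symbols $Z=\{z_{\rho,k}:\rho\in R,\ k=1,2\}$, and put
$$
\Lambda=(\Sigma\setminus\{\alpha\})\cup Z,
\qquad
J=\{j\subseteq\Lambda:\{f,g\}\not\subseteq j\}.
$$
For $\gamma\in\Lambda$ let $[\gamma]=\{j\in J:\gamma\in j\}$, and let $[\alpha]=\mathbf 0$. Note that $[f]\cap[g]=\varnothing$.

For a rule $\rho$ with sides $a=a_1a_2$ and $b=b_1b_2$, define
$$
U_{\rho,k}=[a_k]\cup[b_k]\cup[z_{\rho,k}],\qquad
F^a_{\rho,k}=U_{\rho,k}\setminus[a_k],\qquad
F^b_{\rho,k}=U_{\rho,k}\setminus[b_k].
$$
Also put $F_*=J\setminus([f]\cup[g])$. Call the sets $F^a_{\rho,k}$, $F^b_{\rho,k}$ and $F_*$ *flip sets*. The moves at residue $i$ are
$$
(F^a_{\rho,1},F^a_{\rho,2})\ \text{ and }\ (F^b_{\rho,1},F^b_{\rho,2})\ \text{ for }\rho\in R_i,
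\qquad (F_*,\varnothing),\qquad(\varnothing,F_*).
$$
Property 1 is immediate.

*Acceptance.* The two moves of $\rho$ simulate it, at every position where it is allowed:
$$[a_1][a_2]\leftrightarrow U_{\rho,1}U_{\rho,2}\leftrightarrow[b_1][b_2].$$
So $\mathbf 0^n\approx[f]^n\approx[g]^n$ for large $n$. Adding $F_*$ at every position gives $[g]^n\approx(J\setminus[f])^n$. Complementing $\mathbf 0^n\approx[f]^n$ gives $\mathbf 1^n\approx(J\setminus[f])^n$. Hence $\mathbf 0^n\approx\mathbf 1^n$.

*Rejection.* Let $L$ be the invariant from Lemma 4. Define the following blocks and their decodings, where $e,e_1,e_2\in\Sigma\setminus\Delta$.

| Type | Block | Decoding |
|---|---|---|
| plain | $[e]$ | $e$ |
| star | $F_*$ | $\alpha$ |
| double | $([e_1]\cup F^a_{\rho,1})([e_2]\cup F^a_{\rho,2})$, where $a$ is either side of $\rho\in R$ and $e_k\in\{\alpha,a_k\}$ | $e_1e_2$ |

Let $L'$ consist of the words having a decomposition into blocks whose decoding lies in $L$. Decoding preserves positions. The language $L'$ is regular, since a finite automaton can guess the decomposition while checking its decoding. It contains the empty word. The letter $\mathbf 0$ occurs only in the plain block $[\alpha]$, so $\mathbf 0^pw\in L'\iff w\in L'$.

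We need four facts about the letters that occur in blocks.

**(A)** *A letter disjoint from some flip set is plain.* The element $Z\in J$ lies in every flip set, and every non-plain letter contains a flip set.

**(B)** *A plain letter $[e]$ is disjoint from $F^a_{\rho,k}$ only if $e\in\{\alpha,a_k\}$. It is disjoint from $F_*$ only if $e=\alpha$.* Otherwise the intersections contain $\{e,z_{\rho,k}\}$ and $\{e\}$, respectively.

**(C)** *A letter containing $F^a_{\rho,k}$ is the $k$-th letter of a double block for $\rho$.* This flip set contains the element $\{z_{\rho,k}\}$. That element lies in no plain letter and in no $U_{\rho',k'}$ with $(\rho',k')\ne(\rho,k)$, which excludes all other letters of plain and double blocks. The flip set also contains at least one of $\{z_{\rho,k},f\}$ and $\{z_{\rho,k},g\}$, so it is not contained in $F_*$.

**(D)** *A letter containing $F_*$ is a star block.* The empty subset of $\Lambda$ is an element of $F_*$, but not of any $[\gamma]$.

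Since $F_*\subsetneq J$, fact (D) shows that $\mathbf 1$ does not occur in $L'$. To prove closure, fix a word of $L'$ with its decomposition and apply one move.

- **Adding or removing $F_*$.** By (A), (B) and (D), this exchanges a plain block $[\alpha]$ with a star block. The decoding is unchanged.

- **Adding $(F^a_{\rho,1},F^a_{\rho,2})$.** By (A) and (B), the two letters are plain blocks $[e_1],[e_2]$ with $e_k\in\{\alpha,a_k\}$. They become a double block with the same decoding.

- **Removing one of the two pairs belonging to $\rho$.** By (C), the two letters form a single double block for $\rho$. Name the sides of $\rho$ so that this block is $([e_1]\cup F^a_{\rho,1})([e_2]\cup F^a_{\rho,2})$. Removing the pair for side $a$ gives $[e_1][e_2]$, with the same decoding.

  Suppose instead that we remove the pair for side $b$. We claim that $e_k=a_k$ for both $k$. This is clear if $a_k=\alpha$. Otherwise, since $a_k\ne b_k$, the element $\{a_k\}$ lies in $F^b_{\rho,k}\setminus F^a_{\rho,k}$. It must therefore lie in $[e_k]$, which proves the claim.

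  The block is thus $U_{\rho,1}U_{\rho,2}$, and the move produces $[b_1][b_2]$. Replacing $a_1a_2$ by $b_1b_2$ in the decoding is an allowed application of $\rho$, so the new word is in $L$. In particular $b_1,b_2$ are not dead, and $[b_1],[b_2]$ are plain blocks.

In every case the result lies in $L'$. ∎

## 4. From switches to identification

Fix a switch system of period $p\ge3$. For $i\in\mathbb Z/p$ and $j\in J$, create roots $H_i,S_{ij}$ and sinks $Y_i,T_{ij}$, with edges
$$
H_i\to Y_i\leftarrow H_{i+1},
\qquad
Y_i\leftarrow S_{ij}\to T_{ij}.
$$
The only undirected cycle is $H_0,Y_0,H_1,Y_1,\ldots,H_{p-1},Y_{p-1}$. The target $Q$ is the set of all sinks.

One dataset, $B$, consists of all the $H$, $S$ and $Y$ variables. For $F\subseteq J$, put
$$O_i(F)=\{T_{ij}:j\in F\}\cup\{S_{ij}:j\notin F\}.$$
For each move $(F,F')$ at residue $i$, include the dataset
$$
D(i,F,F')=\{H_i,H_{i+2},Y_i,Y_{i+1}\}\cup O_i(F)\cup O_{i+1}(F').
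$$
This dataset omits $H_{i+1}$. Below, $c(j)\in\{0,1\}$ denotes the indicator of $j\in c$.

### 4.1 A derivation forces identification

We use two standard facts about operators on complex Hilbert spaces [Sim05, Chapters 2–3].

- The product of two integral operators with square-integrable kernels $a(x,y)$ and $b(y,x)$ is trace class, with trace $\iint a(x,y)b(y,x)$.
- By Lidskii's theorem, the trace of a trace-class operator is the sum of its nonzero eigenvalues, counted with algebraic multiplicity.

For finite state spaces, both are elementary matrix facts.

**Lemma 6.** If trace-class operators $W_0,W_1$ on the same space satisfy $W_0^n=W_1^n$ for all sufficiently large $n$, then $\operatorname{tr}W_0=\operatorname{tr}W_1$.

*Proof.* Let $V$ be the generalized eigenspace of $W_0$ for an eigenvalue $\lambda\ne0$. It is finite-dimensional, and $W_0$ is invertible on it. Given $v\in V$, write $v=W_0^nw$ with $n$ large. Then
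$$W_1v=W_1^{n+1}w=W_0^{n+1}w=W_0v.$$
So $V$ is contained in the generalized $\lambda$-eigenspace of $W_1$. By symmetry the two spaces are equal. Now apply Lidskii's theorem. ∎

**Proposition 7.** If $\mathbf 0^n\approx\mathbf 1^n$ for all sufficiently large $n$, then the instance has no counterexample.

*Proof.* Let $P^0,P^1$ be models that agree on all datasets. Fix measurable sets $E_i$ and $E_{ij}$ in the state spaces of $Y_i$ and $T_{ij}$. Observing these events gives functions
$$
\begin{aligned}
k_i(h,h',s)&=P^\varepsilon\big(Y_i\in E_i\mid H_i=h,\ H_{i+1}=h',\ (S_{ij})_j=s\big),\\
\varphi^\varepsilon_{ij}(s_j)&=P^\varepsilon(T_{ij}\in E_{ij}\mid S_{ij}=s_j).
\end{aligned}
$$
By agreement on $B$, the law $\mu_i$ of $H_i$ and the law $\nu_i$ of $(S_{ij})_j$ do not depend on $\varepsilon$. The same holds for $k_i$ almost everywhere, so we may use one version for both models.

For $c\subseteq J$, let $M_i(c):L^2(\mu_{i+1})\to L^2(\mu_i)$ be the operator with bounded kernel
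$$
m_i^c(h,h')=\int k_i(h,h',s)\prod_{j\in J}\varphi_{ij}^{c(j)}(s_j)\,d\nu_i(s).
$$
Thus switch $j$ selects which model supplies the mechanism of $T_{ij}$.

Take a move $(F,F')$ at residue $i$, and letters $c,d$ with $c\cap F=d\cap F'=\varnothing$. Put
$$
\Phi_i(c,F)=1_{\{Y_i\in E_i\}}\prod_{j\in F}1_{\{T_{ij}\in E_{ij}\}}\prod_{j\notin F}\varphi_{ij}^{c(j)}(S_{ij}).
$$
For bounded measurable real functions $u,v$, consider
$$u(H_i)\,\Phi_i(c,F)\,\Phi_{i+1}(d,F')\,v(H_{i+2}).$$
Although its definition uses both models, this is one fixed function of the variables in $D(i,F,F')$. Its expectations under $P^0$ and $P^1$ are therefore equal.

The roots are independent, and the sinks are independent given the roots. Since $H_i,H_{i+1},H_{i+2}$ are distinct, the two expectations are
$$
\langle u,M_i(c)M_{i+1}(d)v\rangle
\quad\text{and}\quad
\langle u,M_i(c\cup F)M_{i+1}(d\cup F')v\rangle.
$$
Such functions $u,v$ span dense subspaces, so
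$$M_i(c)M_{i+1}(d)=M_i(c\cup F)M_{i+1}(d\cup F'). \tag{2}$$

By (2), the product $M_0(c_0)M_1(c_1)\cdots M_{n-1}(c_{n-1})$, with operator indices modulo $p$, depends only on the $\approx$-class of $c_0\cdots c_{n-1}$. Define
$$
W_0=M_0(\mathbf 0)\cdots M_{p-1}(\mathbf 0),
\qquad
W_1=M_0(\mathbf 1)\cdots M_{p-1}(\mathbf 1).
$$
These operators are trace class. Since $\mathbf 0^{pn}\approx\mathbf 1^{pn}$, we have $W_0^n=W_1^n$ for all large $n$. By Lemma 6 their traces are equal. The trace formula gives
$$
\operatorname{tr}W_\varepsilon
=P^\varepsilon(Y_i\in E_i\text{ and }T_{ij}\in E_{ij}\text{ for all }i,j).
$$
The two laws of $Q$ thus agree on all measurable rectangles, so they are equal. ∎

### 4.2 An invariant gives a counterexample

**Proposition 8.** Suppose there is an invariant $L'$ based at $\mathbf 0$ in which $\mathbf 1$ does not occur. Then the instance has a finite positive counterexample with rational probabilities. All its variables except the $H_i$ have at most four values.

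*Proof.* **Step 1: matrices.** For a word $u$ and a language $K$, write $u^{-1}K=\{v:uv\in K\}$. Let $\mathcal K_i$ be the set of nonempty languages $u^{-1}L'$ with $|u|\equiv i\pmod p$. These sets are finite because $L'$ is regular. They are nonempty because $\mathbf 0^p\in L'$.

For $c\subseteq J$, let $N_i(c)$ be the $\mathcal K_i\times\mathcal K_{i+1}$ matrix whose $(K,K')$ entry is $1$ if $c^{-1}K=K'$, and $0$ otherwise. The $(K,K'')$ entry of $N_i(c)N_{i+1}(d)$ then indicates whether $(cd)^{-1}K=K''$. Closure of $L'$ gives
$$N_i(c)N_{i+1}(d)=N_i(c\cup F)N_{i+1}(d\cup F') \tag{3}$$
for every rule (1) at residue $i$.

Since $\mathbf 1$ does not occur in $L'$, and since $(\mathbf 0^p)^{-1}L'=L'$, we also have
$$
N_i(\mathbf 1)=0,
\qquad
\operatorname{tr}\big(N_0(\mathbf 0)\cdots N_{p-1}(\mathbf 0)\big)\ge1. \tag{4}
$$

**Step 2: the models.** In both models the roots are independent and uniform, with
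$$
H_i=(K_i,\sigma_i)\in\mathcal K_i\times\{\pm1\},
\qquad
S_{ij}=\big(s_{ij}^{(0)},s_{ij}^{(1)}\big)\in\{\pm1\}^2 .
$$
All sinks take values in $\{\pm1\}$, so their kernels are determined by their conditional means. Put $\eta=2^{-|J|-1}$. In model $P^\varepsilon$, set
$$
\begin{aligned}
\mathbb E^\varepsilon[T_{ij}\mid\text{parents}]&=\tfrac12\,s_{ij}^{(\varepsilon)},\\
\mathbb E^\varepsilon[Y_i\mid\text{parents}]&=\eta\,\sigma_i\sigma_{i+1}\sum_{c\subseteq J}N_i(c)_{K_iK_{i+1}}\prod_{j\in J}s_{ij}^{(c(j))}.
\end{aligned}
$$
All these means are rational and have absolute value at most $1/2$. Both models are therefore finite positive. They differ only in the mechanisms of the $T_{ij}$, so they agree on $B$.

**Step 3: agreement on $D(i,F,F')$.** The roots in this dataset have the same law in both models. Condition on them. A law on sign vectors is determined by the means of all products of coordinates. It therefore suffices to compare the mean of each nonempty product of sinks in the dataset.

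To compute such a mean, multiply the conditional means above and average over the roots outside the dataset. There are four cases.

- If the product contains neither $Y_i$ nor $Y_{i+1}$, it is a product of $T$ variables whose parents are averaged out. Its mean is zero.
- If it contains exactly one of $Y_i,Y_{i+1}$, averaging over $\sigma_{i+1}$ gives zero.
- If it contains both but omits a $T$ variable of the dataset, then every term contains exactly one of the two signs of that variable's parent. Averaging over this parent gives zero.
- Otherwise it contains all the sinks of the dataset.

In the last case, use the identity $\mathbb E[s^{(r)}s^{(\varepsilon)}]=1_{\{r=\varepsilon\}}$. Write $\varepsilon F$ for $\varnothing$ when $\varepsilon=0$, and for $F$ when $\varepsilon=1$. The conditional mean is
$$
\frac{\eta^2\sigma_i\sigma_{i+2}}{2^{|F|+|F'|}\,|\mathcal K_{i+1}|}
\sum_{\substack{c\subseteq J\setminus F\\ d\subseteq J\setminus F'}}
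\big(N_i(c\cup\varepsilon F)\,N_{i+1}(d\cup\varepsilon F')\big)_{K_iK_{i+2}}
\prod_{j\notin F}s_{ij}^{(c(j))}\prod_{j\notin F'}s_{i+1,j}^{(d(j))}.
$$
By (3), this does not depend on $\varepsilon$.

**Step 4: disagreement on $Q$.** In the product of the conditional means of all sinks, each $\sigma_i$ occurs twice and cancels. Averaging over the $S_{ij}$ retains only the term $c=\varepsilon J$ for each $i$. Hence
$$
\mathbb E^\varepsilon\Big[\prod_iY_i\prod_{i,j}T_{ij}\Big]
=\frac{\eta^p}{2^{p|J|}\prod_i|\mathcal K_i|}\,
\operatorname{tr}\big(N_0(\varepsilon J)\cdots N_{p-1}(\varepsilon J)\big).
$$
By (4), this is positive for $\varepsilon=0$ and zero for $\varepsilon=1$. ∎

### 4.3 Proof of Theorem 1

For version (a), compile $\pi$ into a machine with empty input and take $p=3$. Lemmas 4 and 5 and Propositions 7 and 8 give all the claims.

For version (b), fix a universal machine, let $x$ encode $\pi$, and take an even $p\ge\max(4,|x|+2)$. Then $R$ and $J$ are fixed, and the maximum degree is $|J|+2$. It remains to reduce the number of datasets.

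Keep $B$. For each move $(F,F')$ and each parity, merge all the datasets $D(i,F,F')$ with $i$ of that parity into their union. This leaves at most $4|R|+5$ datasets.

The merging does not change the set of counterexamples. Agreement on a union implies agreement on its parts. Conversely, suppose two models agree on $B$ and on the parts. Condition on all $H_i$ of the chosen parity, whose joint law is common to the two models. The remaining variables of different parts are then independent, because they involve disjoint sets of sinks and of unconditioned roots. The conditional law of the part indexed by $i$ depends only on $(H_i,H_{i+2})$, and is determined almost surely by the marginal on $D(i,F,F')$. The models therefore agree on the union. ∎

## 5. Consequences

### Proof of Corollary 2

For fixed finite state-space sizes, the existence of a positive counterexample is an existential sentence over the real numbers. It is decidable by Tarski's theorem. Trying all sizes shows that the nonidentifiable instances are recursively enumerable. So identifiability is in $\Pi^0_1$.

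For hardness, take any program $\tau$. By Kleene's recursion theorem, we can compute a program $\pi$ that alternates steps of two processes:

- It runs $\tau$, and rejects if $\tau$ halts.
- It enumerates the nonidentifiable instances, and accepts if $I(\pi)$ appears.

The program $\pi$ cannot accept, since Theorem 1 would then make $I(\pi)$ identifiable. If $\tau$ halts, $\pi$ therefore rejects, and $I(\pi)$ is nonidentifiable. If $\tau$ does not halt, then $I(\pi)$ never appears in the enumeration, so it is identifiable. This reduces nonhalting to identifiability, using either version of Theorem 1.

In particular, the identifiable instances are not recursively enumerable, which rules out a sound and complete effective proof system. A computable bound on counterexample sizes would give a decision procedure by Tarski's theorem, so there is no such bound. ∎

### Proof of Corollary 3

Accepting and rejecting programs are *computably inseparable*: no decidable set contains all the former and none of the latter. Otherwise the recursion theorem would give a program that tests its own membership and does the opposite.

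Given $I(\pi)=(G,\mathcal D,Q)$, add a variable $\Theta$ and fix a topological order of $G$. Let $\operatorname{pre}(V)$ be the set of vertices preceding $V$. Take the premises
$$
V\perp\!\!\!\perp\big(\operatorname{pre}(V)\setminus\operatorname{pa}(V)\big)\ \big|\ \operatorname{pa}(V)\cup\{\Theta\}\quad(V\in G),
\qquad
\Theta\perp\!\!\!\perp D\quad(D\in\mathcal D),
$$
and the conclusion $\Theta\perp\!\!\!\perp Q$.

Suppose $\pi$ accepts, and take any distribution on standard Borel spaces that satisfies the premises. The first group of premises gives a version $P_\theta$ of the conditional law given $\Theta=\theta$ that is a model of $G$. By the second group, outside one null set of values $\theta$, all these models agree on every dataset. By Theorem 1 they also agree on $Q$. So the conclusion holds.

Suppose $\pi$ rejects. Let $\Theta$ be a fair bit choosing between the two models of the counterexample. This distribution is finite and strictly positive. It satisfies the premises and violates the conclusion. Computable inseparability now proves the first two claims.

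For densities, partition $\mathbb R$ into intervals of positive length, one for each value of a given variable. Replace that variable by a sample from a positive density on the corresponding interval. Do this for every variable, using independent noise. The resulting joint density is everywhere positive. Each new variable determines the old one and otherwise carries only independent noise, so CI statements on disjoint sets keep their truth values. The same inseparability argument applies. ∎

### Variants of the identification problem

**Other model classes.** By Theorem 1 and computable inseparability, identification is undecidable over every class of models that contains the finite positive ones. Dropping positivity or allowing continuous variables does not help. Requiring faithfulness does not help either. Karvanen [Kar26, Theorem 10] proves that, without missing data, a query is nonidentifiable among positive models exactly when it is nonidentifiable among positive faithful models.

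**A nonempty intervention.** Add a root $X$ with an edge $X\to Y_0$, include $X$ in every dataset, and ask for $P(Q\mid do(X))$. If $\pi$ accepts, apply Theorem 1 conditionally on each value of $X$ in a pair of finite positive models. If $\pi$ rejects, extend the counterexample by a fair bit $X$ that $Y_0$ ignores. So identifying the effect of a single treatment from observational marginals is undecidable.

## 6. Scope

The theorem concerns identification over all models of a graph, with unrestricted state-space sizes. With prescribed finite sizes the problem is decidable, as the proof of Corollary 2 shows. The constant in Theorem 1(b) comes from a universal machine, and I have not determined the least number of datasets that gives undecidability. The separate problem of identifying the target law of a missing-data graph from its observed-data law is not addressed here.
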